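\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\hbc}{HBC}
\DeclareMathOperator{\hc}{HSC}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\prob}{Prob}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\C\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\let\epsilon=\varepsilon

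\begin{document}

\title{Random complex submanifolds are negatively curved}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a random hypersurface of degree $d$ in $\CP^n$, drawn from the Fubini--Study measure, carries a K\"ahler metric of negative holomorphic sectional curvature with probability tending to one as $d\to\infty$. The metric is uniformly close to the induced one, and its holomorphic sectional curvature is at most $-d^{1-\epsilon}$ everywhere. For a random complete intersection of codimension $r$, the probability of carrying a Hermitian metric of negative holomorphic bisectional curvature tends to one if $2r\geq n$, which is the optimal range. This metric can be chosen K\"ahler if $3r\geq 2n-2$. The constructions work in every complex projective manifold.
\end{abstract}

\maketitle

\section{Introduction}
Let $(Z,g)$ be a Hermitian manifold and let $R^g$ be the curvature tensor of its Chern connection. For non-zero vectors $X,Y\in T^{1,0}_xZ$, the \emph{holomorphic bisectional curvature} and the \emph{holomorphic sectional curvature} are
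$$\hbc_{(Z,g)}(X,Y)=\frac{R^g(Y,\bar Y,X,\bar X)}{|X|_g^2|Y|_g^2}\qquad\text{and}\qquad \hc_{(Z,g)}(X)=\hbc_{(Z,g)}(X,X).$$
Suppose that $Z$ is compact. If $\hc<0$, then $Z$ is Kobayashi hyperbolic. The inequality $\hbc<0$ says that the cotangent bundle is Griffiths positive, and it forces this bundle to be ample.

Both consequences are known to hold generically in large degree. A general hypersurface of $\CP^n$ is hyperbolic, as Kobayashi conjectured~\cite{siu,brotbek}. A general complete intersection of codimension at least $n/2$ has ample cotangent bundle, as Debarre conjectured~\cite{debarre,BD,xie}. These theorems do not provide negatively curved Hermitian metrics. Indeed, some hyperbolic surfaces have no metric with $\hc<0$~\cite{demailly,BG}, and some ample bundles are not Griffiths positive~\cite{DX}.

\subsection{Probabilistic setting}
We show that the curvature conditions themselves are typical. We use the model of Shiffman and Zelditch~\cite{SZ}, in the form studied by Ancona and Gayet~\cite{AG}. Let $M$ be a complex projective manifold of dimension $n$. Let $(L,h)$ be a Hermitian holomorphic line bundle on $M$ whose Chern form $\omega$ is positive, and let $g$ be the corresponding K\"ahler metric. Let $(E,h^E)$ be a Hermitian holomorphic vector bundle of rank $r$. Choose a basis $(S_j)$ of $H^0(M,E\otimes L^d)$ which is orthonormal for the $L^2$ product defined by $h^E\otimes h^d$ and $\omega^n/n!$. We denote by $\mu_d$ the law of
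$$s=\sum_j a_jS_j,$$
where the $a_j$ are independent standard complex Gaussian variables. For large $d$, the zero set $Z(s)$ is almost surely smooth of codimension $r$. We write $O(d^{-\infty})$ for a quantity which is $O(d^{-m})$ for every $m$.

\begin{example}[Kostlan polynomials]\label{kostlan}
Take $M=\CP^n$, $L=\mathcal O(1)$ with its Fubini--Study metric, and $E$ trivial. Then $Z(s)$ is cut out by $r$ independent polynomials $\sum_{|I|=d}a_I\binom{d}{I}^{1/2}z^I$. For $r=1$, its law is the normalized Fubini--Study volume on the projective space of hypersurfaces of degree $d$.
\end{example}

\subsection{Statement of the main results}
Ancona and Gayet~\cite{AG} considered the induced metric $g_{|Z(s)}$. They proved that the expected fraction of the volume where $\hc<-d^{1-\epsilon}$ tends to one if $2r\geq n$, and that the same holds for $\hbc$ if $3r\geq 2n-1$. For the induced metric these bounds on $r$ cannot be lowered. For instance, a hypersurface of $\CP^n$ with $n\geq3$ has a direction of positive holomorphic sectional curvature at each of its points. Our main result is that, after a small correction of the metric, the curvature is negative at every point, and in a larger range of codimensions.

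\begin{theorem}\label{main}
Let $1\leq r\leq n-1$, let $M$, $(L,h)$, $(E,h^E)$ and $g$ be as above, and let $0<\epsilon<1$. In each of the following cases, for all $s$ outside a set of $\mu_d$-measure $O(d^{-\infty})$, there is a smooth Hermitian metric $g_s$ on $M$ with $\|g_s-g\|_{C^0}\leq d^{-\epsilon/3}$ and with the stated properties.
\begin{enumerate}
\item[(S)] (Holomorphic sectional curvature) For every $r$, the metric $g_s$ is K\"ahler, cohomologous to $g$, and
$$\hc_{(Z(s),g_s)}\leq -d^{1-\epsilon}\quad\text{everywhere on }Z(s).$$
\item[(H)] (Bisectional curvature, Hermitian metrics) If $2r\geq n$, then
$$\hbc_{(Z(s),g_s)}\leq -d^{1-\epsilon}\quad\text{everywhere on }Z(s).$$
\item[(K)] (Bisectional curvature, K\"ahler metrics) If $3r\geq 2n-2$, then the inequality in \textup{(H)} holds with $g_s$ K\"ahler and cohomologous to $g$.
\end{enumerate}
\end{theorem}

The curvatures are those of the restriction of $g_s$ to $Z(s)$. Assertion (S) includes hypersurfaces of every dimension, and it is a curvature version of Kobayashi's conjecture for random hypersurfaces. Assertion (H) plays the same role for Debarre's conjecture, and its range is sharp.

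\begin{corollary}[Sharp threshold]\label{threshold}
In the setting of Example~\ref{kostlan}, the probability that $Z(s)$ has a Griffiths positive cotangent bundle tends to one as $d\to\infty$ if $2r\geq n$. It is zero if $2r<n$.
\end{corollary}

When $Z(s)$ is a surface, the hypothesis of (K) reads $n\geq 4$ and is therefore sharp too. Thus a random complete intersection surface in $\CP^4$ carries a K\"ahler metric with $\hbc<0$ with probability tending to one. We do not know whether (K) holds in the remaining range $n/2\leq r<(2n-2)/3$.

\begin{corollary}[Almost-sure negativity]\label{almost}
Let $(s_d)_d$ be a random sequence such that $s_d$ has law $\mu_d$, and let $0<\epsilon<1$. Almost surely, the conclusions of Theorem~\ref{main} hold for all large $d$. Moreover, for all large $d$, every holomorphic map $f$ from the unit disc to $Z(s_d)$ satisfies $|f'(0)|_g\leq d^{-1/2+\epsilon}$.
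\end{corollary}

The closest deterministic result is due to Mohsen~\cite{mohsen}. Using Donaldson's method, he constructed complete intersections of every large degree whose induced metric has $\hc<0$ if $3r\geq 2n$, and $\hbc<0$ if $4r\geq 3n-1$. His submanifolds are special and his metric is the given one. In Theorem~\ref{main} the submanifold is typical and the metric depends on it.

Let us describe the proof. At scale $1/\sqrt d$, the induced curvature is negative except near the directions annihilated by the second fundamental form. Correcting it there amounts to solving a linear differential inequality. We solve it by induction on the dimension of a slice. The induction hypothesis makes the inequality uniformly elliptic at large scales, so that a Hopf barrier $|z|^{-2A}$ solves it outside a ball. The ball is filled in by a rare configuration, in which the section looks like a random section for a \emph{different} metric on $L$. By ergodicity this configuration occurs somewhere, and the Hopf barrier carries its effect to any distance. A multiscale argument then gives the result on $M$. The proof yields no effective bound on $d$.

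Several ingredients come from elsewhere. The use of local configurations of positive probability goes back to~\cite{NS,GW}, and their role here resembles that of critical droplets in bootstrap percolation~\cite{AL}. The decomposition of a sparse set in Lemma~\ref{sparse} is due to G\'acs~\cite{gacs}, in the form given in~\cite{BH}. Truncating a white noise to gain independence is standard in the percolation of Gaussian fields, see~\cite{MV}. The stratification in Lemma~\ref{local} follows a scheme used for plurisubharmonic functions in~\cite{DF,catlin}. Avoiding sets of jets of large codimension is also the basis of~\cite{mohsen}.

\section{A linear formula for the curvature}\label{linear}
In this section we recall that an upper bound for the curvature can be tested by an expression which is linear in the metric. We then introduce the corresponding flat model.

Let $f:(\C^2,0)\to M$ be a holomorphic germ in the variables $(a,b)$. In local coordinates put $X=\partial_af(0)$, $Y=\partial_bf(0)$ and $W=\partial_a\partial_bf(0)$. For a field $\alpha$ of Hermitian forms, define
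\begin{equation}\label{Lalpha}
\cL\alpha(f):=\partial_b\partial_{\bar b}\big(\alpha(\partial_af,\partial_af)\big)(0)
=(\partial_Y\bar\partial_Y\alpha)(X,X)+2\,\mathrm{Re}\,(\partial_Y\alpha)(X,W)+\alpha(W,W).
\end{equation}
If $\alpha$ is a metric with Chern connection $\nabla$, then completing the square in $W$ gives
\begin{equation}\label{bochner}
\cL\alpha(f)=|\nabla_b\partial_af(0)|^2_\alpha-R^\alpha(Y,\bar Y,X,\bar X).
\end{equation}

\begin{lemma}\label{criterion}
Let $Z\subset M$ be a complex submanifold and let $\alpha$ be a Hermitian metric on $M$. For non-zero $X,Y\in T_xZ$,
$$-|X|_\alpha^2|Y|_\alpha^2\hbc_{(Z,\alpha)}(X,Y)=\min_f\cL\alpha(f),$$
where $f$ ranges over the germs $(\C^2,0)\to (Z,x)$ with first derivatives $X$ and $Y$.
\end{lemma}
\begin{proof}
Apply~\eqref{bochner} on $Z$. In coordinates on $Z$, the mixed derivative of $f$ is arbitrary.
\end{proof}

We shall work on slices $\C^q=\C^q\times\{0\}\subset\C^n$, where $1\leq q\leq n$. We write $B_t$ for the open ball of radius $t$ centered at $0\in\C^q$. The three cases of Theorem~\ref{main} are treated together, each under its own hypothesis on $r$. In each case we specify a set $\cP\subset\CP^{n-1}\times\CP^{q-1}$ of pairs of directions, a space of smooth \emph{correctors} $\phi$ on $\C^q$, and an operator $P$ of order $k$.
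\begin{itemize}
\item In case (S), $\cP$ consists of the pairs with $X=Y\in\C^q$. Correctors are real functions, $k=4$, and $P\phi(w,X,Y)=\partial_X\bar\partial_X\partial_Y\bar\partial_Y\phi(w)$.
\item In case (K), we only use $q=n$, and $\cP$ consists of all pairs. Correctors, $k$ and $P$ are as in case (S).
\item In case (H), $\cP$ consists of all pairs. Correctors take values in the Hermitian forms on $\C^n$, $k=2$, and $P\phi(w,X,Y)=(\partial_Y\bar\partial_Y\phi)_w(X,X)$. A real function $\phi$ is identified with the corrector $\phi\,|X|^2$.
\end{itemize}
Points of $\cP$ are represented by unit vectors. Functions on $\cP$ are extended to be homogeneous of degree two in $|X|$ and in $|Y|$. A linear change of coordinates on $\C^q$ acts on $\C^n$ by fixing the last $n-q$ coordinates.

A \emph{datum} on an open subset of $\C^q$ is a holomorphic map $G=(G^0,G^1)$ with values in $\C^r\times\Hom(\C^{n-q},\C^r)$. It represents the first order expansion
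$$\tilde G(w,y)=G^0(w)+G^1(w)y$$
along $\C^q$ of a map from $\C^n$ to $\C^r$. For $q=n$ it is just a map to $\C^r$. Its \emph{defect} is
$$e_G(w,X,Y)=|\tilde G|+|D\tilde G(X)|+|D\tilde G(Y)|+|D^2\tilde G(X,Y)|,$$
where everything is evaluated at $(w,0)$ and $(X,Y)\in\cP$. Its \emph{flat set} is the analytic set $\cF(G)=\{e_G=0\}$. For $\Sigma\subset\cP$, we write $\cF_\Sigma(G)$ for the part of $\cF(G)$ where $(X,Y)\in\Sigma$. By the Leibniz rule,
\begin{equation}\label{gauge}
e_{\varphi G}\leq C(|\varphi|+|D\varphi|+|D^2\varphi|)\,e_G
\end{equation}
for every holomorphic function $\varphi$. In particular $\cF(\varphi G)=\cF(G)$ if $\varphi$ does not vanish.

When $k=4$, the chain rule gives, for $\phi(z)=F(|z|^2)$,
\begin{equation}\label{radial}
P\phi=F''''\,|\langle X,z\rangle\langle Y,z\rangle|^2+F'''\,\big|\langle X,z\rangle Y+\langle Y,z\rangle X\big|^2+F''\,Q,
\end{equation}
where $Q=|X|^2|Y|^2+|\langle X,Y\rangle|^2$.

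\begin{lemma}\label{bump}
There is $C_1\geq1$ such that for every $\lambda\geq2$ there is a corrector $b_\lambda$, compactly supported in $B_\lambda$, with $\|b_\lambda\|_{C^k}\leq C_1\lambda^3$ and $Pb_\lambda\geq\one_{\bar B_1}-C_1/\lambda$ on $\C^q\times\cP$.
\end{lemma}
\begin{proof}
Let $b=(1+|z|^2)^{(k-1)/2}$. Then $Pb>0$. For $k=2$ this is the strict plurisubharmonicity of $b$. For $k=4$, put $t=|z|^2$. The coefficient of $F'''$ in~\eqref{radial} is at most $t|X\otimes Y+Y\otimes X|^2=2tQ$. Since $F''''>0>F'''$, we get
$$Pb\geq(F''+2tF''')Q=\tfrac34(1+t)^{-3/2}Q>0.$$
Multiply $b$ by a constant so that $Pb\geq1$ on $\bar B_1$. Set $b_\lambda=\chi(z/\lambda)b$, where $\chi\geq0$ has compact support in $B_1$ and equals $1$ on $B_{1/2}$. As $|D^jb|\leq C(1+|z|)^{k-1-j}$, the terms of $Pb_\lambda$ in which $\chi$ is differentiated are $O(1/\lambda)$.
\end{proof}

\section{The Bergman kernel and its local model}\label{bergman}
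This section collects what we need on Gaussian holomorphic sections.

\subsection{Ensembles and charts}
An \emph{ensemble} is one of the following sequences of Hilbert spaces, indexed by $d$.
\begin{enumerate}
\item[(i)] For $q=n$, the spaces $H^0(M,E\otimes L^d)$.
\item[(ii)] The spaces of data on $\C^q$ which are square integrable for the weight $e^{-du}$. Here $u$ is smooth, strictly plurisubharmonic, and equal to $|z|^2$ outside a compact set. We then put $\omega=\frac{i}{2\pi}\partial\bar\partial u$, and $h^E$ is the standard Hermitian product.
\end{enumerate}
From now on we integrate against $dV=(d\cdot\omega)^q/q!$. In case (i), this only multiplies the random section by a constant. Let $\Pi_d$ be the orthogonal projection of $L^2$ onto the space of the ensemble. The Gaussian section can be written $s=\Pi_d\xi$, where $\xi$ is the complex white noise on $L^2$. The restrictions of $\xi$ to disjoint sets are independent.

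In case (i), a \emph{chart} consists of holomorphic coordinates $z$, holomorphic frames of $E$ and $L$, and a relatively compact subset $U$ of their domain. We write $e^{-u}$ for the squared norm of the frame of $L$. In case (ii), a chart consists of linear coordinates and an arbitrary subset $U\subset\C^q$. Let $H_x=(u_{i\bar j}(x))$. The chart is \emph{$\epsilon_0$-flat} if $H_x$ and the matrix $h^E(x)$ are within $\epsilon_0$ of the identity for all $x\in U$.

For $x\in U$ and $p=\sqrt d\,x$, we define the \emph{local representative} of $s$ at $p$ by
$$G_p(w)=s\big(x+w/\sqrt d\big)\,e^{-d\,a_x(w/\sqrt d)},\qquad a_x(\zeta)=\tfrac12u(x)+\sum_i u_i(x)\zeta_i+\tfrac12\sum_{i,j} u_{ij}(x)\zeta_i\zeta_j,$$
where $s$ is read in the frames. By Taylor's formula, the squared pointwise norm of the section at $x+w/\sqrt d$ equals
\begin{equation}\label{weight}
|G_p(w)|_{h^E}^2\exp\big(-H_x(w,w)+O(|w|^3/\sqrt d)\big).
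\end{equation}
For $\eta>0$, the \emph{almost flat set} is
$$\cF^\eta=\{(p,X,Y)\in\sqrt d\,U\times\cP:\ e_{G_p}(0,X,Y)\leq\eta\}.$$
Let $\dist_d$ be the distance of the metric with matrix $d\,H_x$.

\begin{theorem}[\cite{MM,MM15,KMM}]\label{kernel}
For every ensemble the following holds.
\begin{enumerate}
\item There are $C,c>0$ such that $|\Pi_d(x,y)|\leq Ce^{-c\dist_d(x,y)}$ for all $x,y$ and all large $d$.
\item In any chart and for any $t>0$, the difference between the covariance $\mathbb E[G_p(w)G_p(w')^*]$ and $e^{H_x(w,w')}h^E(x)^{-1}$ tends to $0$ as $d\to\infty$, uniformly in $x\in U$ and $w,w'\in B_t$.
\end{enumerate}
\end{theorem}

The first assertion is the main estimate of~\cite{MM15}. The second is the leading term of the near-diagonal expansion. We refer to~\cite[Theorem 4.2.1]{MM} for compact manifolds, and to~\cite{KMM} for manifolds of bounded geometry, which include case (ii). It follows that $|\Pi_d|-e^{-\dist_d^2/2}\to0$ uniformly at bounded distance. By dominated convergence, for each $R\geq1$ and all large $d$,
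\begin{equation}\label{schur}
|\Pi_d|\leq2\qquad\text{and}\qquad \sup_x\int_{\dist_d(x,y)\geq R}|\Pi_d(x,y)|\,dV(y)\leq C_qe^{-R^2/4}.
\end{equation}
It will matter that $C_q$ does not depend on the ensemble. Only the lower bound on $d$ does.

\begin{lemma}\label{quadratic}
Let $T$ be a Hilbert--Schmidt operator from $L^2$ to a Hilbert space. If $\|T\|^2\leq\lambda$ and $\|T\|_{\mathrm{HS}}^2\leq\lambda m$, then $\prob[\|T\xi\|^2\geq t]\leq e^{m-t/(2\lambda)}$.
\end{lemma}
\begin{proof}
Let $\lambda_j$ be the eigenvalues of $T^*T$. Then $\mathbb E\,e^{\|T\xi\|^2/(2\lambda)}=\prod_j(1-\frac{\lambda_j}{2\lambda})^{-1}\leq e^{\sum_j\lambda_j/\lambda}\leq e^m$. Apply Markov's inequality.
\end{proof}

Take for $T$ the operator $\Pi_d$ followed by restriction to a ball. The mean value inequality then gives, uniformly in $p\in\sqrt d\,U$ and in large $d$,
\begin{equation}\label{tail}
\prob\big[\sup\nolimits_{B_1}|G_p|\geq t\big]\leq Ce^{-ct^2}.
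\end{equation}

\subsection{The Bargmann--Fock datum}
For $u=|z|^2$, the law of $G(w)=s(w/\sqrt d)$ does not depend on $d$. The components of $G$ are independent copies of $\sum_Ia_Iw^I/\sqrt{I!}$. We call $G$ the \emph{Bargmann--Fock datum}, and we denote its almost flat set by $\cF^\eta(G)$. Its local representatives are
$$G_p(w)=G(p+w)e^{-|p|^2/2-\langle w,p\rangle}.$$
The operators $G\mapsto G_p$ are unitary on the Fock space, and $(G_p)_v$ equals $G_{p+v}$ up to a constant of modulus one. They tend weakly to $0$ as $|p|\to\infty$, as one checks on reproducing kernels. Hence, for $p\neq0$, the map $G\mapsto G_p$ preserves the Gaussian measure and is mixing.

Put $\|G\|_t=\sup_{B_t}|G|e^{-|w|^2/2}$. By~\eqref{tail} and a union bound,
\begin{equation}\label{sup}
\prob\big[\|G\|_{4R}\leq\sqrt R\big]\to1\quad\text{as }R\to\infty.
\end{equation}
Let $G'$ be any datum on $B_t$, and define $G'_p$ by the same formula. Let $p,p'\in B_{t-3}$ with $|p-p'|\leq1$. By the Cauchy estimates, there is $\vartheta\in\R$ such that the $l$-jets at the origin satisfy
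\begin{equation}\label{cauchy}
|j^lG'_{p'}(0)-e^{i\vartheta}j^lG_p(0)|\leq C_l\big(\|G'-G\|_t+|p-p'|\,\|G\|_t\big).
\end{equation}

\section{From barriers to correctors}\label{transfer-section}
The main result of this section is Proposition~\ref{transfer}. It turns a property of the Bargmann--Fock datum on one large ball into a global property of every ensemble. Throughout, a statement holds with probability at least $t$ if it holds on a Borel set of probability at least $t$.

\begin{definition}\label{correctable}
A continuous function $\rho:\cP\to\R$ is \emph{correctable} if there are $\epsilon_0,\eta>0$ with the following property. For every ensemble and every $\epsilon_0$-flat chart $U$ there is $d_0$ such that, for all $d\geq d_0$, all $N\geq2$ and all $\Omega\subset\sqrt d\,U$ of diameter at most $N$, with probability $1-O(N^{-\infty})$ there is a corrector $\phi$ satisfying
$$\|\phi\|_{C^k}\leq N^{o(1)}\qquad\text{and}\qquad P\phi+\rho\geq0\ \text{ on }\cF^\eta\cap(\Omega\times\cP).$$
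The bounds $O(N^{-\infty})$ and $N^{o(1)}$ depend only on $\rho$ and $N$.
\end{definition}

The correctable functions form a convex cone $\cC$. It contains the non-negative functions and is invariant under $U(q)$. Its interior $\cC^\circ$ in $C^0(\cP)$ consists of the $\rho$ such that $\rho-\delta\in\cC$ for some $\delta>0$. Our aim is to prove that $0\in\cC^\circ$, or equivalently that $-1\in\cC$.

\begin{definition}\label{removable}
Let $\Sigma\subset\cP$ be closed, let $K\geq2$, and put $\kappa_K=\frac14(3K)^{-2q}$. A \emph{$(K,R)$-barrier} for a datum $G$ is a corrector $\phi$, compactly supported in $B_{KR}$, such that
$$P\phi>\one_{\bar B_R}-\kappa_K\quad\text{on }\cF_\Sigma(G).$$
The set $\Sigma$ is \emph{removable} if there are $K\geq2$ and $a>0$ such that the Bargmann--Fock datum $G$ has the following property with probability tending to one as $R\to\infty$:
\begin{equation}\label{robust}
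\text{every datum $G'$ on $B_{2KR}$ with $\|G'-G\|_{2KR}\leq R^{-a}$ has a $(K,R)$-barrier.}
\end{equation}
\end{definition}

We first show that a sparse set of exceptional balls does no harm. We shall use repeatedly that a $1$-separated set has at most $(3D)^{2q}$ points in a ball of radius $D\geq1$.

\begin{lemma}\label{sparse}
There is $\theta_0>0$ with the following property. Let $\Gamma\subset\C^q$ be $1$-separated and of diameter at most $N$. Let $\mathcal B\subset\Gamma$ be a random subset with $\prob[S\subset\mathcal B]\leq\theta_0^{|S|}$ for all $S\subset\Gamma$. Then, with probability $1-O(N^{-\infty})$, there is a corrector $\Theta$ with $\|\Theta\|_{C^k}\leq N^{o(1)}$ and
$$P\Theta\geq\one_{\mathcal B+\bar B_1}-\tfrac14\quad\text{on }\C^q\times\cP.$$
\end{lemma}
\begin{proof}
Put $\lambda_j=2^{j+3}C_1$, $D_0=1$ and $D_{j+1}=8\lambda_jD_j$, so that $\log D_j=O(j^2)$. A $0$-cluster is a one-point subset of $\Gamma$. A $(j+1)$-cluster is a set of diameter at most $D_{j+1}$ which is a disjoint union of two $j$-clusters. Thus a $j$-cluster has $2^j$ points. Let $n_j$ be the maximal number of $j$-clusters through a given point. Then $n_0=1$ and $n_{j+1}\leq(3D_{j+1})^{2q}n_j^2$. Since $\sum_j2^{-j}\log(3D_j)<\infty$, we get $n_j\leq C_2^{2^j}$ for a constant $C_2$. Take $\theta_0=1/(2C_2)$.

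Let $\mathcal B_j$ be the union of the $j$-clusters contained in $\mathcal B$, so that $\mathcal B=\mathcal B_0\supset\mathcal B_1\supset\cdots$. For $J=\lceil(\log N)^{1/3}\rceil$,
$$\prob[\mathcal B_J\neq\emptyset]\leq(3N)^{2q}\,2^{-2^J}=O(N^{-\infty}).$$
Assume that $\mathcal B_J=\emptyset$. For $j<J$, choose a maximal subset $\Gamma_j\subset\mathcal B_j\setminus\mathcal B_{j+1}$ whose mutual distances exceed $2D_j$. Two distinct points $p,p'\in\Gamma_j$ lie in disjoint $j$-clusters contained in $\mathcal B$. The union of these clusters is not a $(j+1)$-cluster, so
$$|p-p'|>D_{j+1}-2D_j\geq6\lambda_jD_j.$$
With the correctors of Lemma~\ref{bump}, set
$$\Theta(w)=\sum_{j<J}\sum_{p\in\Gamma_j}(3D_j)^k\,b_{\lambda_j}\Big(\frac{w-p}{3D_j}\Big).$$
For fixed $j$ the terms have disjoint supports. The closed balls of radius $3D_j$ around the points of $\Gamma_j$, for $j<J$, cover $\mathcal B+\bar B_1$. Since $\sum_jC_1/\lambda_j=1/4$, the inequality follows. Finally $\|\Theta\|_{C^k}\leq CD_J^4=N^{o(1)}$.
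\end{proof}

\begin{proposition}\label{transfer}
Let $\Sigma$ be removable, and let $\rho\geq0$ be a continuous function on $\cP$ which is positive outside $\Sigma$. Then $\rho\in\cC^\circ$.
\end{proposition}
\begin{proof}
\emph{Step 1: choice of constants.} Let $K$ and $a$ be as in Definition~\ref{removable}. Fix $\theta>0$ with $8\theta\leq\theta_0^{2(24K)^{2q}}$. Fix $R$ so large that~\eqref{robust} has probability greater than $1-\theta$. Step 2 imposes a further lower bound on $R$, which depends only on $n,r,K,a,\theta$. Put $\tau=R^{-a}$.

Choose a compact set $\cK$ of entire data satisfying~\eqref{robust}, of probability greater than $1-\theta$. Let $\cK^t$ be the set of data on $B_{2KR}$ at distance at most $t$ from $\cK$ for the norm $\|\cdot\|_{2KR}$. By Montel's theorem, $\cK^\tau$ is compact for locally uniform convergence.

Let $G\in\cK^\tau$ and let $\phi$ be a barrier for $G$. The subset of $\bar B_{KR}\times\cP$ where $P\phi\leq\one_{\bar B_R}-\kappa_K$ is compact, and $\rho+e_G$ is positive on it. So $\rho+e_{G'}$ has a uniform positive lower bound there for $G'$ near $G$. By compactness of $\cK^\tau$, there are $\Lambda,\eta'>0$ and a finite list of correctors supported in $B_{KR}$ such that, for each $G\in\cK^\tau$, some $\phi$ in the list satisfies
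\begin{equation}\label{uniform}
P\phi+\Lambda\rho\geq\one_{\bar B_R}-\kappa_K\quad\text{on }\{e_G\leq\eta'\}\cap(\bar B_{KR}\times\cP).
\end{equation}
None of these choices involves the ensemble.

\emph{Step 2: the bad points are sparse.} Consider an ensemble, an $\epsilon_0$-flat chart $U$, and $\Omega\subset\sqrt d\,U$. We take $\epsilon_0$ small in terms of the choices above, and then $d$ large. Let $\Gamma$ be a maximal $R$-separated subset of $\Omega$. Call $p\in\Gamma$ \emph{good} if $G_p\in\cK^\tau$, and \emph{bad} otherwise.

The law of a centered Gaussian holomorphic map on $B_{3KR}$ depends weakly continuously on its covariance. Hence Theorem~\ref{kernel} gives
\begin{equation}\label{onepoint}
\prob[G_p\notin\cK^{\tau/3}]\leq\theta\quad\text{for all }p\in\Gamma.
\end{equation}
In the rescaled coordinates $\sqrt d\,z$, let $s^p=\Pi_d(\one_{B(p,4KR)}\xi)$. Let $\hat G_p$ be the local representative of $s^p$ at $p$. By~\eqref{weight} and the mean value inequality,
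$$\|G_p-\hat G_p\|_{2KR}^2\leq C\int_{B(p,3KR)}|s-s^p|^2\,dV,$$
where $C$ depends only on $q$.

For $S\subset\Gamma$, the sum of these integrals over $p\in S$ is $\|T\xi\|^2$, where $T$ maps $L^2$ to $\bigoplus_{p\in S}L^2(B(p,3KR))$. The $p$-th component of $T$ has kernel $\Pi_d(x,y)\one_{y\notin B(p,4KR)}$, which vanishes unless $\dist_d(x,y)\geq R$. The balls $B(p,3KR)$ have multiplicity at most $(9K)^{2q}$. By~\eqref{schur} and Schur's test,
$$\|T\|^2\leq Ce^{-R^2/2}\qquad\text{and}\qquad\|T\|_{\mathrm{HS}}^2\leq C|S|R^{2q}e^{-R^2/4},$$
with $C=C(n,r,K)$. If $R$ is large, Lemma~\ref{quadratic} applies with $\lambda=e^{-R}$ and $m=|S|$. It gives
\begin{equation}\label{truncation}
\prob\big[\|G_p-\hat G_p\|_{2KR}>\tau/3\text{ for all }p\in S\big]\leq\exp\big(|S|(1-cR^{-2a}e^R)\big)\leq\theta^{|S|}.
\end{equation}

By~\eqref{onepoint} and~\eqref{truncation}, each event $\{\hat G_p\notin\cK^{2\tau/3}\}$ has probability at most $2\theta$. These events are independent when $p$ ranges over an $8KR$-separated set $S'\subset\Gamma$. At a bad point, either this event occurs or $\|G_p-\hat G_p\|_{2KR}>\tau/3$. If all points of $S'$ are bad, one of the two alternatives occurs for at least half of them. Therefore
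$$\prob[\text{all points of }S'\text{ are bad}]\leq2^{|S'|}(2\theta)^{|S'|/2}=(8\theta)^{|S'|/2}.$$
Every $S\subset\Gamma$ contains such a set $S'$ with $|S'|\geq(24K)^{-2q}|S|$. So all points of $S$ are bad with probability at most $\theta_0^{|S|}$.

\emph{Step 3: the corrector.} Apply Lemma~\ref{sparse}, rescaled by $R$, to the set of bad points, and let $\Theta$ be the resulting corrector. For each good $p$, let $\phi_p$ be given by~\eqref{uniform} for $G_p$. Put
$$\phi=\Theta+\sum_{p\text{ good}}\phi_p(\cdot-p),$$
so that $\|\phi\|_{C^k}\leq N^{o(1)}$.

Let $w\in\Omega$ and $|w-p|\leq KR$. By~\eqref{weight}, $G_p(w-p+\cdot)$ is the product of $G_w$ with a holomorphic function which is bounded on $B_1$ in terms of $KR$. By~\eqref{gauge}, there is $\eta>0$ such that $(w,X,Y)\in\cF^\eta$ implies $e_{G_p}(w-p,X,Y)\leq\eta'$. Each $w\in\Omega$ is within $R$ of some point of $\Gamma$, and within $KR$ of at most $(3K)^{2q}$ of them. Summing the inequalities, we obtain
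$$P\phi+(3K)^{2q}\Lambda\rho\geq1-\tfrac14-\tfrac14\quad\text{on }\cF^\eta\cap(\Omega\times\cP).$$
Hence $\rho-\big(2(3K)^{2q}\Lambda\big)^{-1}$ is correctable.
\end{proof}

\section{Flat sets without integral curves}\label{curves}
In this section we find the removable sets from which the argument starts. Define on $\cP$ the functions
$$\rho_1=\begin{cases}|X_1Y_1|^2&\text{in cases (S) and (K)},\\ |X|^2|Y_1|^2&\text{in case (H)},\end{cases}
\qquad\qquad\rho_2=\min_{\zeta\in\C}\sum_{i=1}^n|X_i|^2|\zeta-Y_i|^2.$$
Here $Y_i=0$ for $i>q$, and $\rho_2$ is only used in case (H).

\begin{proposition}\label{start}
The following sets $\Sigma$ are removable:
\begin{enumerate}
\item the whole of $\cP$, when $q=1$;
\item the zero set of $\rho_2$, in case \textup{(H)};
\item the zero set of $\rho_1$, in case \textup{(K)}.
\end{enumerate}
\end{proposition}

Fix one of these sets $\Sigma$. It is a finite union of products of projective subspaces. In (2), the components are indexed by the non-empty sets $I\subset\{1,\dots,n\}$: the vector $X$ is supported in $I$, and the $Y_i$ with $i\in I$ are all equal. Each of them has dimension at most $(|I|-1)+(n-|I|)=n-1$.

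An \emph{integral curve} of a datum $G$ is a holomorphic germ $t\mapsto(\gamma(t),X(t))\in\C^q\times\C^n$ such that $\gamma'\neq0$, $X\neq0$ and $(\gamma,X,\gamma')\in\cF_\Sigma(G)$ for all $t$.

\begin{lemma}\label{local}
A datum on $B_{2R}$ without integral curves has a $(2,R)$-barrier.
\end{lemma}
\begin{proof}
Write $\cF=\cF_\Sigma(G)$. For a closed analytic subset $S\subset B_{2R}$, let $S'$ be the union of its singular locus and of the set of $w\in S$ for which some $(w,X,Y)\in\cF$ has $Y$ in the Zariski tangent space $T_wS$. By Remmert's proper mapping theorem, $S'$ is analytic.

Suppose that $S'$ contains a non-empty open subset of the regular part of $S$. The analytic set $\{(w,X,Y)\in\cF:w\in S,\ Y\in T_wS\}$ projects onto this open set, so it has a local holomorphic section. Integrating the resulting vector field $Y$ gives an integral curve, a contradiction. Hence $\dim S'<\dim S$. Starting from $S_0=B_{2R}$ and putting $S_{j+1}=S_j'$, we reach $S_{q+1}=\emptyset$.

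By descending induction on $j$, we construct a compactly supported corrector $\phi$ with $P\phi>\one_{\bar B_R}-\kappa_2$ on the part of $\cF$ over $S_j$. We start from $\phi=0$ for $j=q+1$. Suppose that $\phi$ works over $S_{j+1}$. The points of $\cF$ over $S_j$ where the inequality fails form a compact set, which lies over $S_j\setminus S_{j+1}$. Near the projection of such a point, $S_j$ is the zero set of a holomorphic submersion $v$, and $Dv(Y)\neq0$ on the part of $\cF$ over $S_j$. When $k=4$ we also have $Dv(X)\neq0$, since $\cF$ is symmetric in $X$ and $Y$. Let $\chi\geq0$ be a cut-off function with small support. Over $S_j$,
$$P(\chi|v|^k)=\begin{cases}\chi\,|X|^2|Dv(Y)|^2&\text{if }k=2,\\ 2\chi\,\big(|Dv(X)|^2|Dv(Y)|^2+|\langle Dv(X),Dv(Y)\rangle|^2\big)&\text{if }k=4.\end{cases}$$
On the part of $\cF$ over $S_j$, this is non-negative, and it is positive where $\chi>0$. Adding to $\phi$ a large multiple of a finite sum of such correctors completes the induction.
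\end{proof}

\begin{lemma}\label{jets}
There are an integer $l$ and an algebraic cone $\cW$, of codimension greater than $q$ in the space of $l$-jets of data, with the following property. Every integral curve of a datum $G$ passes through a point where the $l$-jet of $G$ lies in $\cW$.
\end{lemma}
\begin{proof}
In (1), take $l=1$ and $\cW=\{j^1G^0=0\}$, which has codimension $2r>1$.

In (2) and (3) we have $2r\geq n$. For (3), this follows from $3r\geq2n-2$ because $r$ is an integer. Along an integral curve,
\begin{equation}\label{conditions}
\tilde G(\gamma)=0,\qquad D\tilde G_\gamma(X)=0,\qquad D\tilde G_\gamma(X')=0.
\end{equation}
The last equation is obtained by differentiating the second and using $D^2\tilde G(X,\gamma')=0$. Let $\nu$ be the generic rank of $(\gamma',X,X')$. Move to a generic point of the curve, taken as the origin, and use one of the coordinates of $\gamma$ as the parameter $t$.

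For fixed $(\gamma,X)$, the equations~\eqref{conditions} modulo $t^l$ impose at least $\nu rl$ independent linear conditions on $j^lG(0)$. To see this, choose $V_2,\dots,V_\nu$ among $X$ and $X'$ so that $\gamma',V_2,\dots,V_\nu$ are independent at $t=0$. Then $(t,y)\mapsto\gamma(t)+\sum_jy_jV_j(t)$ is an embedding. The equations force the coefficients of $t^i$ and $t^iy_j$, for $i<l$, to vanish in the pull-back of $\tilde G$. These conditions are independent on germs of maps $\C^n\to\C^r$. Since $\gamma$ lies in $\C^q$, they involve only the $l$-jet of the associated datum.

Next we check that, after rescaling $X$, the germs $(\gamma,X)$ fall into finitely many families, each described by $m<\nu r$ free functions of $t$ and boundedly many constants.
\begin{itemize}
\item If $\nu=1$, then $\gamma$ is a line and $X=\gamma'$. So $m=0$.
\item In (2) with $\nu\geq2$, the curve $([X],[\gamma'])$ lies in one component of $\Sigma$. So $m\leq n-1<2r$.
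\item In (3) with $\nu=3$, the same argument gives $m\leq2n-3<3r$.
\item In (3) with $\nu=2$, we claim that $m\leq n-1<2r$. This is clear if $X$ is proportional to $\gamma'$. Otherwise we can rescale $X$ so that $X'=c(t)\gamma'$. If $\gamma_1'\equiv0$, the free functions are $c$ and $n-2$ coordinates of $\gamma$. If $\gamma_1'\not\equiv0$, then $X_1\equiv0$, so $c\equiv0$, and the free functions are $n-1$ coordinates of $\gamma$.
\end{itemize}
In each family, the $l$-jets of $(\gamma,X)$ depend polynomially on at most $ml+C$ parameters, with $C$ independent of $l$. Let $\cW$ be the Zariski closure of the union of the corresponding linear spaces of jets. Its codimension is at least the minimum of $(\nu r-m)l-C$ over the families, hence at least $l-C$. Take $l>C+q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{start}]
Take $K=2$ and $a=2q+2$. For the Bargmann--Fock datum, $j^lG_p(0)$ is a non-degenerate Gaussian vector whose law does not depend on $p$. The volume of the $t$-neighbourhood of $\cW$ in a unit ball is at most $Ct^{2q+2}$ for $t\leq1$, uniformly in the ball~\cite{wongkew}. Therefore
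$$\prob[\dist(j^lG_p(0),\cW)\leq t]\leq Ct^{2q+2}.$$
Choose an $R^{-a}$-net of $B_{2R}$ with $O(R^{2q(a+1)})$ points, and take $t=R^{1-a}$. The event above occurs at some point of the net with probability $O(R^{4q+2-2a})=O(R^{-2})$.

Suppose that it does not occur, that $\|G\|_{4R}\leq\sqrt R$, and that $\|G'-G\|_{4R}\leq R^{-a}$. If $R$ is large, then~\eqref{cauchy} shows that $j^lG'_p(0)\notin\cW$ for all $p\in B_{2R}$. The flat set of $G'_p$ is a translate of that of $G'$. By Lemma~\ref{jets}, $G'$ has no integral curve in $B_{2R}$. We conclude by Lemma~\ref{local} and~\eqref{sup}.
\end{proof}

\section{Rare configurations and induction on the dimension}\label{rare}
This section contains the main step, Proposition~\ref{key}: if $\rho_1\in\cC^\circ$, then $0\in\cC^\circ$.

\subsection{A weight admitting a decaying subsolution}
For a positive Hermitian form $H$ on $\C^q$, let $\cC^\circ(H)$ be the set of functions which belong to $\cC^\circ$ when written in $H$-unitary linear coordinates. It is an open convex cone.

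\begin{lemma}\label{seed}
Assume that $q\geq2$ and $\rho_1\in\cC^\circ$. Then there are a smooth strictly plurisubharmonic function $u$ on $\C^q$, a corrector $\Phi$ and a number $A>q$ such that
\begin{enumerate}
\item $u=|z|^2$ and $\Phi=|z|^{-2A}$ outside a compact set;
\item $P\Phi(z,\cdot,\cdot)\in\cC^\circ(H_z)$ for every $z\in\C^q$, where $H_z=(u_{i\bar j}(z))$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof in cases \textup{(S)} and \textup{(K)}]
Fix $0<\delta\leq1$ with $\rho_1-\delta\in\cC$. We look for radial functions $u=\Upsilon(t)$ and $\Phi=F(t)$ of $t=|z|^2$.

Choose $A_0>\max(4/\delta,q+3)$ and put $\beta_0=12A_0/\delta$. Let $I=[1,1+(A_0\beta_0)^{-1}]$, and let $I'=[t_1,t_2]$ be its middle third. Choose a smooth function $\lambda:[0,\infty)\to[0,A_0\beta_0]$ such that
$$\lambda=0\text{ near }0,\qquad\lambda\leq A_0\text{ outside }I,\qquad\lambda\geq A_0\text{ on }[1,\infty),\qquad\lambda=A_0\beta_0\text{ on }I'.$$
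Put $m(t)=\exp(-\int_0^t\lambda(y)\,dy/y)$. Let $F$ be the solution of $F'''=-m$ which tends to $0$ at infinity. For large $t$ it is a positive multiple of $t^{-A}$, where $A=A_0-3$. Moreover $F''>0$ and $tF''''=\lambda m\geq0$. Since $I$ is short, $m(y)\geq e^{-1}(t/y)^{A_0}m(t)$ for $y\geq t>0$. Hence
\begin{equation}\label{Fsecond}
F''(t)=\int_t^\infty m(y)\,dy>\frac{t\,m(t)}{3A_0}=\frac{4t\,m(t)}{\delta\beta_0}.
\end{equation}
As $F''(0)>0$, there is $t_0\in(0,1)$ such that $\delta F''>4tm$ on $[0,t_0]$.

Choose a smooth function $\beta:[0,\infty)\to[1,\beta_0]$ which equals $1$ near $0$ and on $[t_2,\infty)$, and equals $\beta_0$ on $[t_0,t_1]$. Define $\Upsilon$ by $1+t\Upsilon''/\Upsilon'=\beta$ and $\Upsilon(t)=t$ for $t\geq t_2$. Then $\Upsilon'>0$. At $z=(\sqrt t,0,\dots,0)$ we have $H_z=\Upsilon'\,\mathrm{diag}(\beta,1,\dots,1)$. By symmetry it suffices to check (2) at these points.

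Up to a scalar, the $H_z$-unitary coordinates of $X$ are $\hat X=(\sqrt\beta X_1,X_2,\dots,X_q)$, and likewise for $Y$. If $|\hat X|=|\hat Y|=1$, then~\eqref{radial} gives
$$P\Phi\geq\frac{t\lambda m}{\beta^2}|\hat X_1\hat Y_1|^2+F''|\hat X_2\hat Y_2|^2-\frac{4tm}{\beta}.$$
Both $|\hat X_1\hat Y_1|^2-\delta$ and $|\hat X_2\hat Y_2|^2-\delta$ lie in $\cC$. So (2) holds wherever
$$\delta F''>4tm/\beta\qquad\text{or}\qquad\delta\lambda>4\beta.$$
The first inequality holds on $[0,t_0]$ by the choice of $t_0$, and on $[t_0,t_1]$ by~\eqref{Fsecond}. The second holds on $[t_1,\infty)$, because $\lambda\geq A_0\beta$ there. Multiplying $F$ by a positive constant gives~(1).
\end{proof}

\begin{proof}[Proof in case \textup{(H)}]
By Propositions~\ref{start} and~\ref{transfer}, $\rho_2\in\cC^\circ$. Fix $0<\delta\leq1$ such that $\rho_1-\delta$ and $\rho_2-\delta$ lie in $\cC$, and put $\delta'=\delta^2/20$.

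On $(\C^*)^q$, put $\hat X_i=X_i/z_i$ and $\hat Y_i=Y_i/z_i$ for $i\leq q$. Put $\hat X_i=X_i$ and $\hat Y_i=0$ for $i>q$. Let $\psi(y)=-1/(1-|y|^2)$ on the unit ball of $\R^q$. For large $T$, put $y(z)=T^{-1}(\log|z_i|^2)_{i\leq q}$ and $\mathcal O=\{|y(z)|<1\}$. Define
$$\Phi_0(X,X)=e^{\psi(y(z))}|\hat X|^2\quad\text{on }\mathcal O.$$
Extended by zero, $\Phi_0$ is smooth and compactly supported. Let $\zeta=T^{-1}\nabla\psi$. Since $|D^2\psi|=o(|\nabla\psi|^2)$ at the boundary of the ball, we can fix $T$ such that $T^{-2}|D^2\psi|\leq\delta'(1+|\zeta|^2)$ everywhere. The functions $\log|z_i|^2$ are pluriharmonic. So, for $|\hat X|=|\hat Y|=1$,
\begin{equation}\label{torus}
e^{-\psi}P\Phi_0\geq\sum_{i=1}^n|\hat X_i|^2\,|\zeta\cdot\hat Y-\hat Y_i|^2-\delta'(1+|\zeta|^2).
\end{equation}
If $|\zeta|^2\leq8/\delta$, the right-hand side is at least $\rho_2(\hat X,\hat Y)-\delta/2$. If $|\zeta|^2\geq8/\delta$, it is at least
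$$\tfrac12|\zeta\cdot\hat Y|^2-1-2\delta'|\zeta|^2\geq\tfrac12|\zeta|^2\Big(\frac{|\zeta\cdot\hat Y|^2}{|\zeta|^2}-\frac\delta2\Big).$$
In both cases it belongs to $\cC^\circ$ as a function of $(\hat X,\hat Y)$.

Choose a smooth strictly subharmonic function $v$ on $\C$ with $v_{z\bar z}=|z|^{-2}$ for $e^{-T}\leq|z|^2\leq e^T$. Cut off $\sum_iv(z_i)$ far away from $\mathcal O$, and add a large multiple of a convex non-decreasing function of $|z|^2$. We take the latter to vanish near $\bar{\mathcal O}$, to have positive derivative from the start of the cut-off region onwards, and to be affine at infinity. This gives a strictly plurisubharmonic $u$, affine in $|z|^2$ at infinity, for which the hatted coordinates are $H_z$-unitary on $\mathcal O$. By~\eqref{torus}, $P\Phi_0\in\cC^\circ(H_z)$ on $\mathcal O$, and $P\Phi_0=0$ elsewhere.

We now translate and dilate the coordinates, and add a real affine function to $u$. In this way we may assume that $0\in\mathcal O$ and that $u=|z|^2$ at infinity. We have
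$$P(|z|^{-2A})=A|z|^{-2A-2}\,|X|^2\Big((A+1)\frac{|\langle Y,z\rangle|^2}{|z|^2}-|Y|^2\Big).$$
The forms $H_z$ are uniformly equivalent to the identity. So in suitable $H_z$-unitary coordinates, this function dominates a positive multiple of $\rho_1-C/(A+1)$, with $C$ independent of $z$ and $A$. Fix $A>\max(q,C/\delta)$. Let $\Phi_1$ be a corrector equal to $|z|^{-2A}$ outside a small closed ball centered at $0$ and contained in $\mathcal O$. Then $\Phi=\Lambda\Phi_0+\Phi_1$ satisfies (1) and (2) for large $\Lambda$. Outside the small ball this follows from the convexity of the cones. On the ball it follows from their openness and from compactness.
\end{proof}

\subsection{Propagation}
The weight of Lemma~\ref{seed} is not the Bargmann--Fock weight. We now use the fact that the two weights define equivalent Gaussian measures.

\begin{proposition}\label{key}
If $q\geq2$ and $\rho_1\in\cC^\circ$, then $\cP$ is removable. Consequently $0\in\cC^\circ$.
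\end{proposition}
\begin{proof}
Let $u,\Phi,A$ be given by Lemma~\ref{seed}, with $u=|z|^2$ and $\Phi=|z|^{-2A}$ for $|z|>R_0$. Write $\langle z\rangle=1+|z|$.

\emph{Step 1: a global subsolution for the ensemble of weight $u$.} Cover $\bar B_{2R_0}$ by finitely many small balls. Cover $\{2R_0\leq|z|\leq4R_0\}$ by finitely many small balls contained in $\{|z|>R_0\}$, and add their images under the dilations $z\mapsto2^jz$, $j\geq1$. We obtain a cover $(U_i)$ of $\C^q$ of bounded multiplicity. Let $\ell_i\geq1$ be the dilation factor of $U_i$, so that $\ell_i$ is comparable to $\langle z\rangle$ on $U_i$. There is a subordinate partition of unity with $|D^j\chi_i|\leq C_j\ell_i^{-j}$.

By Lemma~\ref{seed} and the homogeneity of $\Phi$ at infinity, the balls can be chosen so that
$$P\Phi\geq\ell_i^{-2A-k}(\sigma_i+\kappa)\quad\text{on }U_i.$$
Here $\kappa>0$ is fixed, and $\sigma_i$ is correctable in a linear chart which contains $U_i$ and is as flat as Definition~\ref{correctable} requires. Only finitely many functions $\sigma_i$ and finitely many charts are needed, since the standard chart is $0$-flat on $\{|z|>R_0\}$.

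Apply Definition~\ref{correctable} to each set $\sqrt d\,U_i$, with $N=C\ell_i\sqrt d$. The sum of the probabilities of failure tends to $0$ as $d\to\infty$. So there is $\eta>0$ such that, for large $d$ and with probability at least $1/2$, there are correctors $\phi_i$ with
$$\|\phi_i\|_{C^k}\leq(\ell_i\sqrt d)^{1/2}\qquad\text{and}\qquad P\phi_i+\sigma_i\geq0\ \text{ on }\cF^\eta\cap(\sqrt d\,U_i\times\cP)$$
for all $i$. On this event, put
$$\Psi_0(z)=\Phi(z)+\sum_i\ell_i^{-2A-k}\chi_i(z)\,d^{-k/2}\phi_i(\sqrt d\,z).$$
The terms of $P\Psi_0$ in which $\chi_i$ is differentiated are $O\big(\ell_i^{-2A-k}(\ell_i\sqrt d)^{-1/2}\big)$. Fix $d$ so large that they are absorbed by $\kappa/2$. Then $\Psi(w)=\Psi_0(w/\sqrt d)$ satisfies
\begin{equation}\label{global}
P\Psi\geq c\langle w\rangle^{-2A-k}\ \text{ on }\cF^\eta,\qquad|D^j\Psi|\leq C\langle w\rangle^{-2A-j}\ \text{ for }0\leq j<k,
\end{equation}
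with deterministic constants $c,C>0$.

\emph{Step 2: change of measure.} For this fixed $d$, the Hilbert spaces of the ensembles with weights $u$ and $|z|^2$ consist of the same data and have equivalent norms. The difference of the two Hermitian products is an integral over a compact set, so it is given by a trace class operator. Diagonalizing this operator, we find an orthonormal basis for one product which is orthogonal for the other, with squared norms $1+\lambda_j>0$ and $\sum_j|\lambda_j|<\infty$. By Kakutani's theorem, the two Gaussian measures are equivalent.

The local representatives for the two weights agree for $|p|>R_0\sqrt d$. For the other $p$ they differ by factors which stay in a compact family of non-vanishing entire functions. By~\eqref{gauge}, we may therefore decrease $\eta$ so that, with positive probability, the Bargmann--Fock datum $G$ admits a corrector $\Psi$ satisfying~\eqref{global} with $\cF^\eta=\cF^\eta(G)$.

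\emph{Step 3: ergodicity.} The set $\cF^\eta(G_p)$ is the translate of $\cF^\eta(G)$ by $-p$. By ergodicity, almost surely there is $p\in\mathbb Z\times\{0\}^{q-1}$ such that~\eqref{global} holds for $\cF^\eta(G)$ and some $\Psi$, with $\langle w-p\rangle$ in place of $\langle w\rangle$. With probability tending to one as $R\to\infty$, we can take $|p|\leq R/4$.

Let $K\geq2$, and let $\chi$ be the cut-off function from the proof of Lemma~\ref{bump}. For large $R$, on $\cF^\eta(G)$,
$$P\big(\chi(w/(KR))\Psi\big)\geq c(2R)^{-2A-k}\one_{\bar B_R}-C'(KR)^{-2A-k},$$
where $C'$ is deterministic and independent of $K$ and $R$. Since $2A+k>2q$, we can fix $K$ with $C'c^{-1}(2/K)^{2A+k}<\kappa_K$. Finally, let $\|G'-G\|_{2KR}\leq1/R$. For large $R$, \eqref{cauchy} shows that the part of $\cF(G')$ over $B_{KR}$ lies in $\cF^\eta(G)$. So a multiple of $\chi(w/(KR))\Psi$ is a $(K,R)$-barrier for $G'$.

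Thus $\cP$ is removable. Proposition~\ref{transfer}, applied with $\rho=0$, gives $0\in\cC^\circ$.
\end{proof}

\subsection{Slicing}
It remains to obtain the hypothesis of Proposition~\ref{key} from its conclusion in one dimension less.

\begin{proposition}\label{slicing}
In cases \textup{(S)} and \textup{(H)}, let $2\leq q\leq n$. If $0\in\cC^\circ$ in dimension $q-1$, then $\rho_1\in\cC^\circ$ in dimension $q$.
\end{proposition}
\begin{proof}
By Proposition~\ref{transfer} and unitary invariance, it suffices to show that $\Sigma=\{Y_q=0\}$ is removable. Write $w=(w',w_q)$. In cases (S) and (H), the restriction of $P$ to $\Sigma$ involves no derivative in $w_q$. This is the point which fails in case (K).

A datum $G$ on $\C^q$ induces the datum $G^\flat=\big(G^0,(\partial_qG^0,G^1)\big)_{|w_q=0}$ on $\C^{q-1}$, and
$$e_{G^\flat}(w',X,Y)=e_G((w',0),X,Y)\quad\text{for }(X,Y)\in\Sigma.$$
Let $G$ be the Bargmann--Fock datum, and put $G^{[y]}=(G_{(0,y)})^\flat$ for $y\in\C$. The power series expansion shows that $G^{[y]}$ is a Bargmann--Fock datum on $\C^{q-1}$. Its local representative at $w'$ is $(G_{(w',y)})^\flat$.

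Choose a $1/R$-net of the disc $\{|y|\leq2R\}$ with $O(R^4)$ points. Let $(\chi_y)$ be a partition of unity on this disc, subordinate to the discs of radius $2/R$ centered at the points of the net. By hypothesis, $-1$ is correctable in dimension $q-1$. So there is $\eta>0$ such that, with probability tending to one, every $y$ in the net has a corrector $\phi_y$ on $\C^{q-1}$ with
$$\|\phi_y\|_{C^k}\leq\sqrt R\qquad\text{and}\qquad P\phi_y\geq1\ \text{ on }\cF^\eta(G^{[y]})\cap\{|w'|\leq2R\}.$$
By~\eqref{sup}, we may also assume that $\|G\|_{4R}\leq\sqrt R$. With $\chi$ as before, put
$$\phi(w)=\chi\Big(\frac w{2R}\Big)\sum_y\chi_y(w_q)\phi_y(w').$$

Let $\|G'-G\|_{4R}\leq1/R$, and let $(w,X,Y)\in\cF_\Sigma(G')$ with $|w|<2R$. If $\chi_y(w_q)\neq0$, then~\eqref{cauchy} gives $e_{G_{(w',y)}}(0,X,Y)=O(R^{-1/2})$. Hence $(w',X,Y)\in\cF^\eta(G^{[y]})$ for large $R$. It follows that
$$P\phi(w,X,Y)\geq\chi\Big(\frac w{2R}\Big)-O(R^{-1/2}).$$
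So $\phi$ is a $(2,R)$-barrier for $G'$ when $R$ is large.
\end{proof}

\section{Proof of the main results}
We now assemble the preceding results and return to the manifold $M$.

\begin{proposition}\label{final}
For $q=n$, the constant function $-1$ is correctable in each of the three cases.
\end{proposition}
\begin{proof}
In cases (S) and (H), Propositions~\ref{start}(1) and~\ref{transfer} give $0\in\cC^\circ$ for $q=1$. Propositions~\ref{slicing} and~\ref{key} carry this from $q-1$ to $q$, up to $q=n$. In case (K), Propositions~\ref{start}(3) and~\ref{transfer} give $\rho_1\in\cC^\circ$ for $q=n$, and Proposition~\ref{key} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\epsilon_0$ and $\eta$ be given by Definition~\ref{correctable} for $\rho=-1$. Cover $M$ by finitely many open $\epsilon_0$-flat charts $U_i$, with coordinates $z^{(i)}$, and let $(\chi_i)$ be a subordinate partition of unity. Outside an event of probability $O(d^{-\infty})$, the set $Z(s)$ is smooth and the following two properties hold in each chart.
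\begin{itemize}
\item There is a corrector $\phi_i$ with $\|\phi_i\|_{C^k}\leq d^{o(1)}$ and $P\phi_i\geq1$ on $\cF^\eta$. This is Proposition~\ref{final}, with $N=C\sqrt d$.
\item For all $p\in\sqrt d\,U_i$ we have $|DG_p(0)|\leq\log d$. This follows from~\eqref{tail}, a union bound over a net, and the Cauchy estimates.
\end{itemize}
Define a field of Hermitian forms on $M$ by
$$\alpha=\partial\bar\partial\Big(\frac1d\sum_i\chi_i\,\phi_i\big(\sqrt d\,z^{(i)}\big)\Big)\ \text{ in cases (S) and (K)},\qquad\alpha=\sum_i\chi_i\,\phi_i\big(\sqrt d\,z^{(i)}\big)\ \text{ in case (H)}.$$
Then $\|\alpha\|_{C^j}\leq d^{j/2+o(1)}$ for $j\leq2$. Put
$$g_s=g+d^{-\epsilon/2}\alpha.$$
For large $d$, this is a metric with $\|g_s-g\|_{C^0}\leq d^{-\epsilon/3}$. In cases (S) and (K) it is K\"ahler and cohomologous to $g$.

Let $f:(\C^2,0)\to(Z(s),x)$ be a germ whose first derivatives $X,Y$ are unit vectors for $g$. In case (S), assume that $X=Y$. Put $v=|\nabla_b\partial_af(0)|_g$, where $\nabla$ is the connection of $(M,g)$. In each chart $|W|\leq C(1+v)$. By~\eqref{Lalpha} and~\eqref{bochner},
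$$\cL g(f)\geq v^2-C$$
and
\begin{equation}\label{expansion}
\cL\alpha(f)=d\sum_i\chi_i(x)\,P\phi_i\big(\sqrt d\,z^{(i)}(x),X,Y\big)+O\Big(d^{o(1)}\big(\sqrt d\,(1+v)+v^2\big)\Big).
\end{equation}

Suppose first that $v^2\geq d^{1-\epsilon/4}$. Then $d^{-\epsilon/2}|\cL\alpha(f)|\leq d^{-\epsilon/2+o(1)}(d+v^2)=o(v^2)$. So $\cL g_s(f)\geq v^2/2$ for large $d$.

Suppose now that $v^2\leq d^{1-\epsilon/4}$. Work in a chart containing $x$, and put $p=\sqrt d\,x$. The germ $\sqrt d\,\big(f(\cdot/\sqrt d)-x\big)$ takes its values in $\{G_p=0\}$. Differentiating, we find that at the origin
$$G_p=DG_p(X)=DG_p(Y)=0\qquad\text{and}\qquad D^2G_p(X,Y)=-DG_p(W)/\sqrt d=O(d^{-\epsilon/8}\log d).$$
So $p$ and the directions of $X$ and $Y$ define a point of $\cF^\eta$. By~\eqref{expansion}, $\cL\alpha(f)\geq cd$ for some constant $c>0$. Hence $\cL g_s(f)\geq cd^{1-\epsilon/2}-C$.

In both situations $\cL g_s(f)\geq2d^{1-\epsilon}$ for large $d$, uniformly in $f$. Lemma~\ref{criterion} concludes the proof.
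\end{proof}

\begin{proof}[Proof of Corollary~\ref{threshold}]
For $2r\geq n$, this is assertion (H). If $2r<n$, then $2\dim Z(s)>n$. By Schneider's theorem~\cite{schneider}, such a submanifold of $\CP^n$ has no non-zero symmetric differential of positive degree. Its cotangent bundle is therefore not ample, hence not Griffiths positive.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{almost}]
The exceptional probabilities in Theorem~\ref{main} are summable, so the first assertion follows from the Borel--Cantelli lemma. By (S) and the Ahlfors--Schwarz lemma, $|f'(0)|^2_{g_{s_d}}\leq Cd^{\epsilon-1}$ with a universal constant $C$. Since $g\leq2g_{s_d}$ for large $d$, the second assertion follows.
\end{proof}

\end{document}
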